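# The elliptical instability of planar eddies: growing modes and a Weyl law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a smooth planar steady Euler flow, on a torus or in a bounded domain, with nondegenerate stagnation points. We prove that if one of these points is elliptic and non-circular, then the flow has at least $ck$ three-dimensional unstable eigenvalues at every large vertical wavenumber $k$. No symmetry or weak-strain assumption is made. The result follows from a Weyl law for the eigenvalues that approach the positive real axis. On the torus we deduce Navier–Stokes instability at every small viscosity. For a single eddy in a container we deduce nonlinear instability in $L^2$ for the Euler equations.

## 1. Introduction

### The problem and previous results

In 1986 Pierrehumbert [18] proposed, on numerical evidence, that planar eddies with elliptical cores universally have three-dimensional growing modes, with growth rates that persist at arbitrarily short wavelengths. This *elliptical instability* is a standard explanation of how planar flows become three-dimensional [12]. Previous results are of three kinds.

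* **Special flows and formal asymptotics.** Bayly [3] and Waleffe [24] analysed unbounded linear velocity fields. Weak-strain expansions and uniform-vorticity flows in ellipsoids are surveyed in [12]. Formal and numerical constructions of localized modes appear in [4, 21].
* **Essential spectrum.** For general flows, Friedlander–Vishik [9], Lifschitz–Hameiri [14] and Vishik [23] proved that growing wave packets give unstable essential spectrum of the Euler evolution. See [6] for a recent application. This theory does not produce eigenfunctions. The vanishing-viscosity theorem of Shvydkoy–Friedlander [19] applies only to eigenvalues beyond the essential spectrum, and so does not reach these growth rates.
* **Eigenvalues in other settings.** Albritton–Ożański [1] constructed short-wave growing modes of circular vortex columns, where the problem reduces to an ODE. Lin–Zeng [15] treated certain three-dimensional shear flows. Cao-Labora, Colombo, Dolce and Ventura [5] treated planar perturbations of Taylor–Green flows.

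To my knowledge, the existence of elliptical growing modes for general eddies has remained open. We prove it here.

### Results

Let $M$ be a flat two-torus, or a smooth bounded planar domain with normal $\mathbf n$. Let $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$, with $\psi\in C^\infty(\overline M)$, be a steady Euler flow tangent to $\partial M$. **We assume throughout that all critical points of $\psi$ in $\overline M$ are nondegenerate.** Write
$$S=(\partial_ju_i),\qquad \omega=\operatorname{curl}u,\qquad D=u\cdot\nabla,$$
and let $\varphi_t$ be the flow of $u$. Steadiness gives $D\omega=0$.

Let $k>0$ and $h=1/k$. A three-dimensional linear perturbation with velocity $(v,iw)e^{ikx_3}$ and pressure $hqe^{ikx_3}$ satisfies
$$(\partial_t+D)v+Sv+h\nabla q=0,\quad (\partial_t+D)w+q=0,\quad w=h\operatorname{div}v,\quad v\cdot\mathbf n=0. \tag{1}$$
Let $L_k$ be the generator of (1) on $\{v\in H^1(M;\mathbb C^2):v\cdot\mathbf n=0\}$. Its spectrum in $\mathbb H=\{\operatorname{Re}\lambda>0\}$ is discrete (Section 2). Eigenvalues are always counted with algebraic multiplicity.

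The short-wave system of [3, 9, 14] is
$$\dot\xi=-S^{\mathsf T}\xi,\qquad \dot v=-Sv+\frac{2\,\xi\cdot Sv}{1+|\xi|^2}\,\xi . \tag{2}$$
A stagnation point $x_0$ is *elliptic* if the Hessian of $\psi$ there is definite. It is *non-circular* if that Hessian is not a multiple of the identity. Let $\sigma_*$ be the supremum, over $\xi(0)\in\mathbb R^2$, of the Floquet growth rates of (2) with $S\equiv S(x_0)$. This is Bayly's growth rate.

**Theorem 1.** Suppose $u$ has a non-circular elliptic stagnation point $x_0$. Then $\sigma_*>0$. Moreover, for any $0<r<\sigma\le\sigma_*$ and any vertical period $\ell>0$, the following hold.

**(a)** There is $c>0$ such that, for all large $k$, the operator $L_k$ has at least $ck$ eigenvalues in $|\lambda-\sigma|<r$.

**(b)** Let $M$ be a torus. Regard $(u,0)$ as a steady Navier–Stokes flow on $M\times\mathbb R/\ell\mathbb Z$, with viscosity $\nu$ and force $(-\nu\Delta u,0)$. The number of eigenvalues of its linearization in $|\lambda-\sigma|<r$ tends to infinity as $\nu\to0$. The flow is nonlinearly unstable in $L^2$ for all small $\nu$.

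**(c)** Let $M$ be a simply connected domain, and let $x_0$ be the only stagnation point in $\overline M$. There are a smooth divergence-free tangent field $V^0$ on $M\times\mathbb R/\ell\mathbb Z$ and constants $\varepsilon_0,C>0$ with the following property. For all small $\delta>0$, the Euler solution with data $(u,0)+\delta V^0$ is smooth up to a time $t_\delta\le C\log(1/\delta)$, at which its $L^2$ distance from $(u,0)$ is at least $\varepsilon_0$.

For example, (a) and (b) apply to $\psi=\sin(ax_1)\sin(bx_2)$ whenever $0<a<b$. Parts (a) and (c) apply to uniform vorticity in every non-circular ellipse, a flow that is stable in two dimensions.

To state the Weyl law, remove from $M$ the finitely many level sets of $\psi$ that contain a critical point or a boundary component. What remains has full measure and is a finite union of annuli foliated by closed streamlines.

Let $Z$ be the set of pairs $z=(\Gamma,\rho)$, where $\Gamma$ is such a streamline and $\rho\in\mathbb R$. Write $E=\psi|_\Gamma$, let $T$ be the period of $\Gamma$, and set $d\mu=dE\,d\rho/2\pi$.

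Along $\Gamma$, the vector $\xi=\rho\nabla\psi$ solves the first equation in (2). Let $\mathcal M_z$ be the monodromy matrix of the second. It has determinant one, because the coefficient matrix has trace $-\frac d{dt}\log(1+|\xi|^2)$. On the open set
$$Z_+=\{z:\operatorname{tr}\mathcal M_z>2\},$$
write its eigenvalues as $e^{\pm\sigma(z)T}$ with $\sigma(z)>0$.

**Theorem 2 (Weyl law).** Let $\mathcal N_k$ be the counting measure of the eigenvalues of $L_k$ in $\mathbb H$. Every sequence $k\to\infty$ has a subsequence along which $k^{-1}\mathcal N_k$ converges vaguely on $\mathbb H$. Every such limit $\mathcal N$ satisfies
$$\mathcal N(I)=\mu\{z\in Z_+:\sigma(z)\in I\}\qquad\text{for all Borel sets } I\subset(0,\infty).$$

Theorem 2 also gives genuine growing modes for Bayly's centrifugal instability [4] (Section 6). We do not claim that the eigenvalues are exactly real, or that the eigenfunctions are smooth when $u$ has saddles.

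### Method

Our method partly resembles the one that Almog and Henry [2] used for $-h^2\Delta+iV$. They construct quasimodes in a thin layer, where the operator reduces to a separated model. For a non-self-adjoint operator this alone gives no eigenvalue. They therefore compare the operator with its model away from the model's eigenvalue, and use Cauchy's theorem to force a true eigenvalue.

Our layers surround closed streamlines, and the models are periodic ODEs. Their eigenvalues form a continuum, so the small contour of [2] is unavailable. Instead we sum over all the quasimodes and compare determinants. Near separatrices, non-real model eigenvalues can come arbitrarily close to the real axis. Their mass there is exponentially small, and Lemma 8 shows that this is enough.

Regularized determinants were used for planar perturbations in [13]. The one-sided bound of Lemma 7 is in the spirit of Melin–Sjöstrand [17].

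## 2. Reduction to a determinant

Let $\mathcal H=L^2(M;\mathbb C^4)$, with elements $U=(v,\zeta,w)$. The operator $D$, defined as the generator of $U\mapsto U\circ\varphi_t$, is skew-adjoint. Put $\|f\|_{1,h}^2=\|f\|^2+h^2\|\nabla f\|^2$. Constants in this section are uniform for bounded $h$.

Let $P_1,P_2$ be the orthogonal projections onto the closed, mutually orthogonal subspaces
$$\mathcal G_1=\{(h\nabla^\perp a,a,0):a\in H^1_0\},\qquad \mathcal G_2=\{(h\nabla b,0,b):b\in H^1\}.$$
The range of $\Pi=1-P_1-P_2$ is
$$X=\{U:\ \zeta=h\operatorname{curl}v,\ w=h\operatorname{div}v,\ v\cdot\mathbf n=0\}.$$
The Friedrichs–Gaffney inequality states that $\|v\|_{H^1}\le C(\|v\|+\|\operatorname{curl}v\|+\|\operatorname{div}v\|)$ for tangent fields. Thus $\|v\|_{1,h}\asymp\|U\|$ on $X$, and we identify $X$ with the phase space of (1).

Define
$$BU=(1-2P_2)(Sv,0,0)+(0,\ \omega w+hv\cdot\nabla\omega,\ 0),$$
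$$NU=(0,\omega w,0),\qquad A=B\Pi-N.$$

**Lemma 3.**

(i) $\Pi$ preserves $\operatorname{Dom}D$, and $D+B$ maps $X\cap\operatorname{Dom}D$ into $X$.

(ii) $\|AU\|_{1,h}\le C\|U\|$. For fixed $h$ and every integer $s\ge0$, the map $A:H^s\to H^{s+1}$ is bounded.

*Proof.* (i) By the chain rule, $e^{tD}\mathcal G_j$ is the image of $\mathcal G_j$ under multiplication by a matrix $1+O(t)$. Hence $\|e^{tD}P_je^{-tD}-P_j\|=O(t)$. Since $U\in\operatorname{Dom}D$ exactly when $\|e^{tD}U-U\|=O(t)$, each $P_j$ preserves $\operatorname{Dom}D$.

Let $U\in X\cap\operatorname{Dom}D$. The distributional identity
$$\operatorname{curl}(Dv+Sv)=D\operatorname{curl}v+\omega\operatorname{div}v+v\cdot\nabla\omega$$
gives $(D+B)U\perp\mathcal G_1$. For smooth $F=(h\nabla b,0,b)$ we have $DF+(hS^{\mathsf T}\nabla b,0,0)\in\mathcal G_2$. Therefore
$$\langle DU,F\rangle=\langle Sv,h\nabla b\rangle=-\langle BU,F\rangle,$$
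so $(D+B)U\perp\mathcal G_2$.

(ii) Write $A=(B-N)\Pi-NP_2$. The last component of $P_2U$ has $\|\cdot\|_{1,h}$ norm at most $\|U\|$, which bounds $NP_2U$.

The velocity component $v$ of $\Pi U$ satisfies $\|v\|_{1,h}\le C\|U\|$. It remains to bound $(g,0,-b)=(1-P_2)(Sv,0,0)$. Here $\|b\|_{1,h}\le\|Sv\|$, and
$$g\cdot\mathbf n=0,\qquad h\operatorname{div}g=-b,\qquad \operatorname{curl}g=\operatorname{curl}(Sv).$$
Thus $\|g\|_{1,h}\le C\|v\|_{1,h}$. The $H^s$ statement follows in the same way from regularity for the Dirichlet, Neumann and div–curl problems. ∎

By (i), system (1) is $\partial_tU=-(D+B)U$ on $X$, with pressure given by $(h\nabla q,0,q)=-2P_2(Sv,0,0)$. Extend its generator to $\mathcal H$ by
$$\widetilde L=-D-B\Pi=-D-N-A.$$
Part (i) and the skew-adjointness of $D$ give
$$\operatorname{Re}\langle(\lambda-\widetilde L)U,(1-\Pi)U\rangle=\operatorname{Re}\lambda\,\|(1-\Pi)U\|^2. \tag{3}$$
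For $\lambda\in\mathbb H$, it follows that $(\lambda-\widetilde L)U\in X$ implies $U\in X$. So the resolvent and the semigroup preserve $X$, and all generalized eigenvectors with $\lambda\in\mathbb H$ lie in $X$. Hence $\widetilde L$ and $L_k$ have the same eigenvalues in $\mathbb H$, with the same multiplicities.

Put $R_\lambda=(\lambda+D)^{-1}$ and $R=R_1$. Since $N^2=0$ and $N$ commutes with $D$,
$$\mathcal R_\lambda:=(\lambda+D+N)^{-1}=R_\lambda-NR_\lambda^2=C_\lambda R,$$
where $C_\lambda=(1-NR_\lambda)(1+(1-\lambda)R_\lambda)$. Set $K(\lambda)=\mathcal R_\lambda A$, so that
$$\lambda-\widetilde L=(\lambda+D+N)(1+K(\lambda)).$$
There is $\Lambda$ such that $\|K(\lambda)\|\le\frac12$ for $\operatorname{Re}\lambda\ge\Lambda$ and $h\le1$. Since $K$ is compact, the analytic Fredholm theorem shows that the spectrum in $\mathbb H$ is discrete.

Section 4 shows that $K$ is Hilbert–Schmidt. Its regularized determinant [20, Ch. 9]
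$$d_h(\lambda)={\det}_2(1+K(\lambda))$$
is holomorphic on $\mathbb H$. Its zeros are the eigenvalues of $L_k$, with algebraic multiplicity. Indeed,
$$d_h'/d_h=\operatorname{Tr}\big[(\lambda-\widetilde L)^{-1}-\mathcal R_\lambda+K\mathcal R_\lambda\big],$$
and the residues of the right side are the ranks of the Riesz projections.

## 3. Quasimodes and streamline models

Each annulus has coordinates $E'=\psi$ and $\theta\in\mathbb R/\mathbb Z$ in which
$$D=T(E')^{-1}\partial_\theta,\qquad dx=T(E')\,dE'd\theta.$$
Fix $\chi\in C_c^\infty(\mathbb R)$ with $\|\chi\|_{L^2}=1$. For $z=(\Gamma,\rho)$ and $f\in\mathfrak h=L^2(\mathbb R/\mathbb Z;\mathbb C^4)$, define
$$W_zf=T(E')^{-1/2}h^{-1/4}\,\chi\Big(\frac{E'-E}{\sqrt h}\Big)\,e^{i\rho E'/h}f(\theta)$$
on the annulus containing $\Gamma$, and extend by zero. Then $\|W_z\|\le1$. For fixed $z$ and small $h$, $W_z$ is an isometry.

Say that a uniformly bounded, $h$-dependent operator $F$ on $\mathcal H$ has *model* $(F_z)$ if
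$$\|FW_zf-W_zF_zf\|+\|F^*W_zf-W_zF_z^*f\|\to0\qquad(h\to0)$$
for all $z\in Z$ and $f\in\mathfrak h$. Sums, products, adjoints, norm bounds and operator inequalities pass to models.

Let $G=(1-h^2\Delta)^{-1}$ on the torus. For a domain, let $G$ be the compression to $L^2(M)$ of the corresponding operator on $\mathbb R^2$.

**Lemma 4.** Multiplication by a smooth matrix has as its model the restriction of that matrix to $\Gamma$. With $\xi=\rho\nabla\psi|_\Gamma$, the models of $R_\lambda$, $G$ and $P_j$ are
$$(\lambda+T^{-1}\partial_\theta)^{-1},\qquad \frac1{1+|\xi|^2},\qquad \frac{e_je_j^*}{1+|\xi|^2},$$
where $e_1=(i\xi^\perp,1,0)$ and $e_2=(i\xi,0,1)$.

*Proof.* It suffices to take $f$ smooth. The first assertion holds because $W_zf$ is supported within $O(\sqrt h)$ of $\Gamma$. Up to errors $O(\sqrt h)$ in $L^2$,
$$DW_zf=W_zT^{-1}\partial_\theta f,\qquad h\partial_jW_zf=W_z(i\xi_jf),\qquad -h^2\Delta W_zf=W_z(|\xi|^2f).$$
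Applying the bounded inverses gives the claims for $R_\lambda$, $R_\lambda^*$ and $G$.

For $P_2$, split $f$ pointwise along $e_2$ and its orthogonal complement. If $f=be_2$, then $W_zf$ is within $O(\sqrt h)$ of $(h\nabla W_zb,0,W_zb)\in\mathcal G_2$. If $f=(v,\zeta,i\xi\cdot v)$, then $W_zf$ is within $O(\sqrt h)$ of $(W_zv,W_z\zeta,h\operatorname{div}W_zv)\in\mathcal G_2^\perp$. The proof for $P_1$ is the same, with curl in place of divergence. ∎

Thus $B,\Pi,A$ and $K(\lambda)$ have models. The operator $K_z(\lambda)$ is associated, as in Section 2, with the periodic ODE $\dot U=-B_z\Pi_zU$, where $t=T\theta$.

We compute the Floquet multipliers of this ODE. For a solution of (2), the quantities $a=\xi\cdot v$ and $c=\xi^\perp\cdot v$ satisfy
$$\dot a=-\frac{2\,\xi\cdot Sv}{1+|\xi|^2},\qquad \dot c=-\omega a. \tag{4}$$
Hence the bundle $\operatorname{Ran}\Pi_z=\{(v,i\xi^\perp\cdot v,i\xi\cdot v)\}$ is invariant, and on it the ODE is (2). For any solution $U$,
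$$\partial_t\big((1-\Pi_z)U\big)=-(\partial_t+B_z)\Pi_zU\in\operatorname{Ran}\Pi_z,$$
so $|(1-\Pi_z)U|$ is constant. The four multipliers are therefore the eigenvalues of $\mathcal M_z$ and two numbers of modulus one.

The zeros in $\mathbb H$ of $d_z(\lambda)=\det_2(1+K_z(\lambda))$ are thus the $\lambda$ for which $e^{\lambda T}$ is an eigenvalue of $\mathcal M_z$. They are simple. In particular:

**(Z)** *The function $d_z$ has a positive real zero exactly when $z\in Z_+$, and that zero is $\sigma(z)$. Every other zero in $\mathbb H$ satisfies $|\operatorname{Im}\lambda|\ge\pi/T$.*

## 4. Trace asymptotics

By Lemma 3(ii), and a Sobolev extension in the case of a domain, $A=\mathbf 1_M(1-h^2\Delta)^{-1/2}A'$ with $A'$ uniformly bounded. Therefore
$$AA^*\le CG,\qquad A_zA_z^*\le CG_z. \tag{5}$$

Write $R_z$ for the model of $R$. The Green function of $1-\partial_t^2$ on a circle of length $T$ has diagonal value $\frac12\coth(T/2)$. Counting the four components,
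$$\tau(z):=\operatorname{Tr}(R_zG_zR_z^*)=2\coth(T/2)\int_0^T\frac{dt}{1+\rho^2|u|^2}.$$
The next lemma shows that no part of the trace is lost at stagnation points, at separatrices or at the boundary.

**Lemma 5.** We have
$$\lim_{h\to0}h\operatorname{Tr}(RGR^*)=\int_M\frac{\coth(T/2)}{|u|}\,dx=\int_Z\tau\,d\mu<\infty.$$
Moreover, for some $c>0$,
$$\int_{\{T>t\}}\tau\,d\mu\le Ce^{-ct}\qquad(t\ge1). \tag{6}$$

*Proof.* The second equality follows by integrating in $\rho$.

The scalar kernel of $G$ is $G(x,y)=(2\pi h^2)^{-1}\mathsf K_0(|x-y|/h)$, periodized on the torus. Here $\mathsf K_0$ is the modified Bessel function, and $\int_{\mathbb R}\mathsf K_0(|s|)\,ds=\pi$. For $h\le1$,
$$0\le G(x,y)\le Ch^{-2}m\big(\operatorname{dist}(x,y)/h\big),\qquad m(s)=s^{-1/2}e^{-s/2}.$$
Since $R=\int_0^\infty e^{-t}e^{-tD}dt$ and the flow preserves area,
$$\operatorname{Tr}(RGR^*)=2\int_M\int_{\mathbb R}e^{-|t|}\,G(x,\varphi_tx)\,dt\,dx. \tag{7}$$
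To justify this, write $G$ as an integral of heat operators, whose kernels are smooth and positive, and apply Mercer's and Tonelli's theorems.

We claim that for every unit time interval $J$,
$$\big|\{t\in J:\operatorname{dist}(x,\varphi_tx)<s\}\big|\le Cs/|u(x)|.$$
Fix a small $c_0>0$. The claim is trivial if $s\ge c_0|u(x)|$. Otherwise, suppose $t_0$ belongs to the set. Since $u$ is Lipschitz, $|u(\varphi_tx)-u(x)|\le|u(x)|/2$ for $|t-t_0|\le c_0$. During this interval the trajectory advances in the direction $u(x)$ with speed at least $|u(x)|/2$. It therefore spends time at most $4s/|u(x)|$ in the ball. Covering $J$ by intervals of length $c_0$ proves the claim.

Since $m$ is decreasing and integrable, the claim gives
$$h\int_JG(x,\varphi_tx)\,dt\le C/|u(x)|.$$
By nondegeneracy, $1/|u|\in L^p$ for every $p<2$. For fixed $x$ on a closed streamline, substitute $t=jT+hs$ near each return time. This gives
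$$h\int_{\mathbb R}e^{-|t|}G(x,\varphi_tx)\,dt\to\sum_{j\in\mathbb Z}\frac{e^{-|j|T}}{2|u(x)|}=\frac{\coth(T/2)}{2|u(x)|}.$$
Dominated convergence in (7) proves the first assertion.

By the Morse lemma, $T=\oint_\Gamma ds/|\nabla\psi|\le C(1+|\log\delta|)$, where $\delta$ is the distance from $E$ to the critical values of $\psi$. The set where $\psi$ is within $\delta$ of a critical value has area $O(\sqrt\delta)$. Hence $\{T>t\}$ has exponentially small area. Hölder's inequality with $1/|u|\in L^{3/2}$ gives (6). ∎

Write $\|\cdot\|_2$ for the Hilbert–Schmidt norm. By (5) and Lemma 5, locally uniformly for $\lambda\in\mathbb H$,
$$h\|K(\lambda)\|_2^2\le C,\qquad \|K_z(\lambda)\|_2^2\le C\tau(z). \tag{8}$$

**Lemma 6.** Fix $\lambda\in\mathbb H$. If $F$ is a product of at least two factors, each equal to $K(\lambda)$ or $K(\lambda)^*$, then
$$h\operatorname{Tr}F\to\int_Z\operatorname{Tr}F_z\,d\mu.$$

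*Proof.* For a compact set $Z_0\subset Z$ and a finite-rank orthogonal projection $Q$ on $\mathfrak h$, put
$$\Theta=h^{-1}\int_{Z_0}W_zQW_z^*\,d\mu.$$
Plancherel's theorem in $\rho$, followed by integration in $E$, gives $0\le\Theta\le1$. For any operator $F'$ that has a model, dominated convergence gives
$$h\operatorname{Tr}(\Theta F')=\int_{Z_0}\operatorname{Tr}(QW_z^*F'W_z)\,d\mu\to\int_{Z_0}\operatorname{Tr}(QF'_z)\,d\mu. \tag{9}$$

By taking an adjoint and permuting factors cyclically, we may replace $F$ by $RAF''$, where $F''$ has a model and $\|F''\|_2\le Ch^{-1/2}$. Using (5) and $(1-\Theta)^2\le1-\Theta$,
$$|h\operatorname{Tr}((1-\Theta)F)|^2\le Ch\|(1-\Theta)RA\|_2^2\le Ch\operatorname{Tr}\big((1-\Theta)RGR^*\big).$$
By Lemma 5 and (9), the right side converges to
$$C\Big(\int_Z\tau\,d\mu-\int_{Z_0}\operatorname{Tr}(QR_zG_zR_z^*)\,d\mu\Big).$$
This tends to zero as $Z_0\uparrow Z$ and $Q\uparrow1$. In the same limit, $\int_{Z_0}\operatorname{Tr}(QF_z)\,d\mu\to\int_Z\operatorname{Tr}F_z\,d\mu$, because the trace norm of $F_z$ is at most $C\tau(z)$. Applying (9) to $F$ finishes the proof. ∎

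Define
$$\phi_h=h\log|d_h|,\qquad \Phi(\lambda)=\int_Z\log|d_z(\lambda)|\,d\mu(z).$$
Recall that $\log|\det_2(1+K)|\le\frac12\|K\|_2^2$, and that $\log|\det_2(1+K)|\ge-\|K\|_2^2$ when $\|K\|\le\frac12$. By (8), the subharmonic functions $\phi_h$ are locally uniformly bounded above.

Likewise, $\log|d_z|\le C\tau(z)$ locally on $\mathbb H$, and $\log|d_z(\Lambda)|\ge-C\tau(z)$. Fatou's and Tonelli's theorems show that $\Phi$ is subharmonic and not identically $-\infty$. Its Riesz measure is
$$\mathfrak n:=\frac1{2\pi}\Delta\Phi=\int_Z\sum_{d_z(\lambda)=0}\delta_\lambda\ d\mu(z). \tag{10}$$

**Lemma 7.** For every $\lambda\in\mathbb H$, $\limsup_{h\to0}\phi_h(\lambda)\le\Phi(\lambda)$. For $\operatorname{Re}\lambda\ge\Lambda$, $\phi_h(\lambda)\to\Phi(\lambda)$.

*Proof.* Put $Y=(1+K)^*(1+K)-1$. Its spectrum, and that of $Y_z$, lies in a fixed interval $[-1,C]$. We have
$$2\log|{\det}_2(1+K)|=\operatorname{Tr}K^*K+\operatorname{Tr}\big(Y^2g(Y)\big),\qquad g(y)=\frac{\log(1+y)-y}{y^2}.$$
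For finite-rank $K$, this follows from $|\det(1+K)|^2=\det(1+Y)$. Its exponentiated form extends to Hilbert–Schmidt $K$ by continuity. The same identity holds for $K_z$.

Lemma 6 gives
$$h\operatorname{Tr}\big(Y^2f(Y)\big)\to\int_Z\operatorname{Tr}\big(Y_z^2f(Y_z)\big)\,d\mu$$
for polynomials $f$. By (8) and uniform approximation, this holds for all continuous $f$.

Take $f=\max(g,-j)\ge g$ and let $j\to\infty$. Monotone convergence gives the upper bound. If $\operatorname{Re}\lambda\ge\Lambda$, the spectra lie in $[-\frac34,C]$, where $g$ is continuous, so we may take $f=g$. ∎

## 5. Proof of the Weyl law

Jensen's formula and the bounds preceding (10) show that $d_z$ has at most $C_\Sigma\tau(z)$ zeros in any compact set $\Sigma\subset\mathbb H$. Together with (Z) and (6), this gives, for small $\varepsilon$,
$$\mathfrak n\big(\Sigma\cap\{0<|\operatorname{Im}\lambda|<\varepsilon\}\big)\le C_\Sigma e^{-c/\varepsilon}. \tag{11}$$

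**Lemma 8.** Let $\phi,\Phi\in L^1_{\rm loc}(\mathbb H)$ be subharmonic. Suppose that $\phi\le\Phi$ almost everywhere, with equality almost everywhere on $\{\operatorname{Re}\lambda>\Lambda\}$. If the Riesz measure $\mathfrak n$ of $\Phi$ satisfies (11), then the Riesz measures of $\phi$ and $\Phi$ have the same restriction to $(0,\infty)$.

*Proof.* Put $\Psi=\Phi-\phi\ge0$. Fix a compact interval $I\subset(0,\infty)$ containing $\Lambda+1$. For $\lambda=x+iy$, with $x\in I$ and $y>0$ small, let $a(\lambda)$ be the mean of $\Psi$ over the disc $B(\lambda,y/4)$.

Means of $-\phi$ over concentric discs do not increase with the radius. By Jensen's formula, doubling the radius increases the mean of $\Phi$ by at most $\log2$ times the $\mathfrak n$-mass of the larger disc. Hence the mean of $\Psi$ over $B(\lambda,y/2)$ is at most $a(\lambda)+Ce^{-c_1/y}$, where $c_1=c/2$.

Suppose $|\lambda'-\lambda|\le y/8$. The disc defining $a(\lambda')$ lies in $B(\lambda,y/2)$ and has more than one sixth of its area. Since $\Psi\ge0$,
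$$a(\lambda')\le6a(\lambda)+Ce^{-c_1/y}. \tag{12}$$

Call $x\in I$ *flat* if $a(x+iy)=O(y^p)$ as $y\downarrow0$, for every $p$. The point $\Lambda+1$ is flat.

Let $x$ be flat, and iterate (12) along the heights $y_j=(8/9)^jy$. Flatness gives $6^ja(x+iy_j)\to0$. Therefore
$$a(x+iy)\le C\sum_{j\ge1}6^je^{-c_1(9/8)^j/y}\le C'e^{-c_1/y}, \tag{13}$$
with $C'$ independent of $x$.

Next iterate (12) horizontally. For $x'\in I$ with $|x'-x|\le c_1/30$,
$$a(x'+iy)\le C\,6^{8|x'-x|/y}e^{-c_1/y}\le Ce^{-c_1/(2y)}.$$
So $x'$ is flat. The step length $c_1/30$ is fixed. Hence every point of $I$ is flat, and (13) holds throughout $I$.

The same argument applies below the real axis. Each strip $I\times[y,9y/8]$ is covered by $O(1/y)$ of the discs used above. Summing over such strips gives
$$\int_{I\times(-\varepsilon,\varepsilon)}\Psi=O(\varepsilon^3).$$
Take $f\in C_c^\infty(\operatorname{int}I)$ and $\eta\in C_c^\infty(-1,1)$ with $\eta(0)=1$. Then
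$$\Big|\int f(x)\eta(y/\varepsilon)\,d(\Delta\Psi)\Big|\le C\varepsilon^{-2}\int_{I\times(-\varepsilon,\varepsilon)}\Psi\to0.$$
The integral on the left converges to the integral of $f$ against the restriction of $\Delta\Psi$ to the real axis. That restriction therefore vanishes. ∎

*Proof of Theorem 2.* The $\phi_h$ are locally uniformly bounded above and have a finite limit at $\Lambda$. By compactness of subharmonic functions [11, Thm. 4.1.9], every sequence has a subsequence converging in $L^1_{\rm loc}$, and almost everywhere, to a subharmonic function $\phi$. Along this subsequence,
$$k^{-1}\mathcal N_k=\frac1{2\pi}\Delta\phi_h\to\frac1{2\pi}\Delta\phi$$
vaguely. Lemma 7 and (11) verify the hypotheses of Lemma 8. So the limit agrees with $\mathfrak n$ on $(0,\infty)$. By (10) and (Z), this is the stated measure. ∎

## 6. Elliptic points

We prove Theorem 1(a). After a rotation, a reflection if needed, and a change of time scale, the Hessian at $x_0$ is $\operatorname{diag}(\alpha,\beta)$ with $\alpha>\beta>0$ and $\alpha\beta=1$.

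Consider (2) with $S=S(x_0)$. Then $S^2=-1$ and $\omega=\alpha+\beta$. Up to a time shift,
$$\xi=\sqrt s\,(\sqrt\alpha\cos t,\sqrt\beta\sin t),\qquad s\ge0.$$
Put $g=\alpha\cos^2t+\beta\sin^2t$ and $n=1+|\xi|^2=1+sg$. Note that $\ddot g=2\omega-4g$.

As in [24], we reduce to a scalar equation. For $s>0$, the quantities $a=\xi\cdot v$ and $b=\xi\cdot Sv$ determine $v$, because $S$ has no real eigenvalue. They satisfy
$$\dot a=-2b/n,\qquad \frac d{dt}(nb)=2na.$$
Thus $Y=na$ solves the $\pi$-periodic Hill equation
$$\ddot Y+Q_sY=0,\qquad Q_s=4-\frac{2\omega s}{1+sg}. \tag{14}$$
If $\delta(s)$ is its discriminant, the monodromy of (2) over time $2\pi$ has trace $\delta(s)^2-2$.

**Lemma 9.** There is $s>0$ with $\delta(s)<-2$.

*Proof.* Let $\mu_1(s)$ and $\mu_2(s)$ be the lowest eigenvalues of $-\partial_t^2-Q_s$ on $[0,\pi/2]$, with Neumann–Dirichlet and Dirichlet–Neumann conditions respectively. Since $Q_s$ is even, these are the two lowest $\pi$-antiperiodic eigenvalues. By the oscillation theorem for Hill's equation [16], $\delta(s)<-2$ whenever they have opposite signs.

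Both eigenvalues equal $-3$ at $s=0$, and both increase strictly with $s$. As $s\to\infty$, $Q_s\to-\ddot g/g$ uniformly. The limiting operator annihilates the positive periodic function $g$, so its antiperiodic eigenvalues are positive. Hence each $\mu_j$ vanishes at exactly one point $s_j>0$.

Suppose $s_1=s_2=s$, and let $Y_1,Y_2$ be the two positive ground states. Both solve (14). Their boundary conditions give
$$0=\big[\dot Y_1\dot Y_2+Q_sY_1Y_2\big]_0^{\pi/2}=\int_0^{\pi/2}\dot Q_s\,Y_1Y_2\,dt.$$
This is impossible, since $\dot Q_s<0$ on $(0,\pi/2)$. So $s_1\ne s_2$, and any $s$ strictly between them works. ∎

It follows that $\sigma_*>0$. The growth rate of (14) is continuous in $s$ and vanishes at $s=0$, so it takes every value in $(0,\sigma_*)$. Whenever it is positive, the monodromy of (2) has trace greater than $2$.

Now take the streamline $\psi=\psi(x_0)+\varepsilon^2/2$ near $x_0$, with $\rho=\sqrt s/\varepsilon$. As $\varepsilon\to0$, its period tends to $2\pi$, and the coefficients of (2) converge uniformly to those just studied. The monodromy matrices therefore converge as well. Hence
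$$(0,\sigma_*]\subset\overline{\sigma(Z_+)}.$$
For $\sigma$ and $r$ as in Theorem 1, the set $\{z\in Z_+:|\sigma(z)-\sigma|<r\}$ is thus open and nonempty. By Theorem 2,
$$\liminf_{k\to\infty}k^{-1}\mathcal N_k(B(\sigma,r))\ge\mu\{z\in Z_+:|\sigma(z)-\sigma|<r\}>0.$$
This proves Theorem 1(a). ∎

**Centrifugal instability.** The last step, and Section 7, use only that $\sigma>0$ lies in $\overline{\sigma(Z_+)}$. Suppose that some closed streamline satisfies Bayly's condition [4]: $\omega\kappa<0$ along it, where $\kappa$ is the signed curvature. Nearby streamlines then satisfy it too.

Take $\rho\ne0$. Since $\nabla\psi\cdot Su=-\kappa|u|^3$, the off-diagonal coefficients of (4), as a system for $(a,c)$, are $2\kappa|u|/(1+|\xi|^2)$ and $-\omega$. They have the same sign. After replacing $c$ by $-c$ if necessary, the monodromy has positive entries and determinant one, so its trace exceeds $2$. Thus $Z_+\neq\emptyset$, and the number of unstable eigenvalues again grows at least linearly in $k$.

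## 7. Viscous and nonlinear instability

### Proof of Theorem 1(b)

Given an integer $j$, part (a) provides $k\in(2\pi/\ell)\mathbb N$ and a circle in $B(\sigma,r)$ that avoids the spectrum of $\widetilde L$ and encloses at least $j$ eigenvalues. Fix both, and set
$$\widetilde L^\nu=\widetilde L+\nu(\Delta-k^2).$$
On the torus $\Pi$ commutes with $\Delta$, so (3) holds for $\widetilde L^\nu$ with "$\ge$" in place of "$=$". Its unstable generalized eigenvectors therefore lie in $X$, where it is the linearized Navier–Stokes operator at wavenumber $k$.

The operator $R^\nu_\lambda=(\lambda+D-\nu(\Delta-k^2))^{-1}$ has norm at most $1/\operatorname{Re}\lambda$. For smooth $f$,
$$R^\nu_\lambda(\lambda+D)f-f=\nu R^\nu_\lambda(\Delta-k^2)f\to0.$$
Smooth functions form a core for $D$, so $R^\nu_\lambda\to R_\lambda$ strongly, locally uniformly in $\lambda$. Since $R^\nu_\lambda$ acts componentwise, $NR^\nu_\lambda N=0$. Hence
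$$\mathcal R^\nu_\lambda:=(\lambda+D+N-\nu(\Delta-k^2))^{-1}=R^\nu_\lambda-R^\nu_\lambda NR^\nu_\lambda\to\mathcal R_\lambda$$
in the same sense. As $A$ is compact, $\mathcal R^\nu_\lambda A\to K(\lambda)$ in norm.

It follows that $(\lambda-\widetilde L^\nu)^{-1}=(1+\mathcal R^\nu_\lambda A)^{-1}\mathcal R^\nu_\lambda$ converges strongly to $(\lambda-\widetilde L)^{-1}$, uniformly on the circle. The Riesz projections converge strongly, so their rank is at least $j$ for all small $\nu$.

Finally, Friedlander, Pavlović and Shvydkoy [8] proved that a smooth steady Navier–Stokes flow on a torus is nonlinearly unstable in $L^2$ if its linearization has spectrum in $\mathbb H$. ∎

### Proof of Theorem 1(c)

*Step 1: the flow grows polynomially.* Near $x_0$ we have $|u|^2\asymp|\psi-\psi(x_0)|$, and elsewhere $|u|\asymp1$. So $|u(\varphi_tx)|/|u(x)|$ is bounded above and below, uniformly in $t$ and $x\ne x_0$.

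In the frames $(u,u^\perp)/|u|$, the matrix $d\varphi_t$ is triangular. Its diagonal entries are this ratio and its reciprocal. Writing it as a product of unit-time maps gives $\|d\varphi_t\|_\infty\le C(1+|t|)$. Variation of constants and induction give polynomial bounds for all higher derivatives. Hence $e^{-t(D+N)}=(1-tN)e^{-tD}$ grows at most polynomially on each $H^s$.

*Step 2: linear bounds.* Fix $k>0$. By Lemma 3, $A$ is compact on $H^s$. Compact perturbations preserve the essential growth bound, and any growth above that bound comes from eigenvalues [7, §IV.2]. So the growth bound of $e^{t\widetilde L}$ on $H^s$ is at most the supremum of $0$ and the real parts of its eigenvalues. Unstable eigenfunctions are smooth, by iterating $U=-\mathcal R_\lambda AU$.

Negative $k$ are handled by conjugation. For $k=0$, the vertical velocity is transported. The planar vorticity has generator $-D-\nabla\omega\cdot\nabla^\perp\Delta_{\rm Dir}^{-1}$, to which the same argument applies.

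Let $\gamma^*$ be the supremum of the real parts of the unstable eigenvalues over $k\in(2\pi/\ell)\mathbb Z$. Part (a) and the energy identity give $0<\gamma^*\le\|S\|_\infty$. Let $L$ be the three-dimensional linearized operator. For each fixed harmonic and each $\gamma'>\gamma^*$, we have shown that
$$\|e^{tL}V\|_{H^s}\le C_{k,s,\gamma'}\,e^{\gamma't}\|V\|_{H^{s+1}}. \tag{15}$$

*Step 3: Grenier's iteration* [10]. Choose an eigenpair $(\lambda,V)$ with $\gamma=\operatorname{Re}\lambda>\gamma^*/2$. Choose the phase of $V$ so that $V_1=\operatorname{Re}(e^{\lambda t}V)$ satisfies $\|V_1\|_{L^2}\ge ce^{\gamma t}$. With $\mathbb P$ the Leray projection, define for $j\ge2$
$$\partial_tV_j=LV_j-\sum_{i=1}^{j-1}\mathbb P(V_i\cdot\nabla V_{j-i}),\qquad V_j(0)=0.$$
Each $V_j$ contains finitely many harmonics, and $j\gamma>\gamma^*$. By (15) and induction, $\|V_j\|_{H^s}\le C_{j,s}e^{j\gamma t}$ for all $s$.

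Put $\vartheta=\delta e^{\gamma t}$ and $u^a=(u,0)+\sum_{j\le m}\delta^jV_j$. While $\vartheta\le1$, this solves the Euler equations with an $H^3$ error $O(\vartheta^{m+1})$.

Let $u^a+e$ be the exact solution with the same initial data. The standard $H^3$ energy estimate [22] gives
$$\frac d{dt}\|e\|_{H^3}\le C_0\|e\|_{H^3}+C_m\vartheta^{m+1},$$
as long as $\|e\|_{H^3}\le1$ and $\|u^a-(u,0)\|_{H^4}\le1$. The constant $C_0$ does not depend on $m$.

Choose $m$ with $(m+1)\gamma>C_0$, and then a small $\vartheta_0>0$. By Gronwall's inequality and continuation, the solution stays smooth and $\|e\|_{H^3}\le C\vartheta^{m+1}$ until $\vartheta=\vartheta_0$. At that time, $t_\delta=\gamma^{-1}\log(\vartheta_0/\delta)$, its $L^2$ distance from $(u,0)$ is at least
$$c\vartheta_0-C\vartheta_0^2=:\varepsilon_0>0.$$
This proves (c), with $V^0=V_1(0)$. ∎
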